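\documentclass[10pt]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}_p}
\newcommand{\VV}{\mathbb V}
\newcommand{\Be}{\mathbb B_e}
\newcommand{\BdR}{\mathbb B_{dR}}
\newcommand{\cl}[1]{\mathcal{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Res}{Res}

\title{Two-dimensional $p$-adic representations of varieties over $\Q_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
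\keywords{$p$-adic representations, Fontaine--Mazur conjecture, $\cl L$-invariants, Shimura curves}
\subjclass[2020]{11F80, 11S20, 14F30, 11G18}

\begin{document}
\begin{abstract}
Let $p$ be a prime larger than an absolute constant. We prove that a two-dimensional de Rham representation of $G_{\Q_p}$ with special or irreducible Weil--Deligne representation is a subquotient of the \'etale cohomology of a smooth projective variety if and only if its Frobenius eigenvalues are Weil numbers. The Hodge--Tate weights and the Hodge filtration are arbitrary. In particular every $\cl L$-invariant, in every weight, comes from geometry.
\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be a prime and $V$ a representation of $G_{\Q_p}$ over $\Qb$. We say that $V$ \emph{comes from geometry} if it is a subquotient of $H^i(X_{\Qb},\Qb(j))$ for some smooth projective $X/\Q_p$. Such a $V$ is de Rham, and the Frobenius eigenvalues of its Weil--Deligne representation $\WD(V)$ are Weil numbers. In analogy with the Fontaine--Mazur conjecture \cite{FM}, and with the local $\ell$-adic problem discussed in \cite[Chapter 1]{FO}, one asks how far these conditions are from being sufficient. They say nothing about the Hodge filtration, so the main question is which filtrations occur.

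For elliptic curves over $\Q_p$ the answer is due to Volkov \cite{V1} when $p\geq5$, to Bosco \cite{Bo} when $p=3$, and to Castro-Moreno and Freitas \cite{CMF} when $p=2$; see also \cite{V2} for abelian varieties. In their lists an irreducible Weil--Deligne representation carries a projective line of filtrations, and the Serre--Tate theorem realizes every rational point of that line. There is no such theorem when the Hodge--Tate weights differ by two or more. In that case Griffiths transversality prevents the Hodge line of a rank two family of motives from moving at all. The irreducible examples in the literature come from motives over number fields, such as those of modular forms, and they form a countable set. We show that every filtration occurs nonetheless.

\begin{theorem}\label{T:main}
There is an effective absolute constant $p_0$ such that the following holds for $p\geq p_0$. Let $V$ be a two-dimensional de Rham representation of $G_{\Q_p}$ such that $\WD(V)$ is special or irreducible. Then $V$ comes from geometry if and only if the Frobenius eigenvalues of $\WD(V)$ are Weil numbers.
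\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|}
\hline
$\WD(V)$ & Filtrations up to isomorphism & Realized here\\ \hline
special ($N\neq0$) & $\cl L\in\Qb$ & all\\
irreducible & $\alpha\in\mathbb P^1(\Qb)$ & all\\
reducible with $N=0$ & finitely many & not treated\\ \hline
\end{tabular}
\medskip
\caption{Admissible filtrations for fixed $\WD(V)$ and fixed distinct weights.}\label{Ta}
\end{table}

There are only countably many Weil--Deligne representations with Weil eigenvalues, so the last row of Table~\ref{Ta} is countable.

\begin{corollary}
Let $p\geq p_0$.
\begin{enumerate}
\item For every $n\geq1$ and every $\cl L\in\Qb$, the semistable representation with weights $0,n$, Frobenius eigenvalues $p^{(n\pm1)/2}$ and invariant $\cl L$ comes from geometry.
\item Among the two-dimensional de Rham representations of $G_{\Q_p}$ with Weil eigenvalues, all but at most countably many come from geometry.
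\end{enumerate}
\end{corollary}

We do not settle the last row of the table. The constant $p_0$ enters only through a theorem of Fakhruddin, Khare and Patrikis \cite{FKP}, which makes $V$ a limit of local representations of newforms. The rest of the proof works for $p\geq5$.

These newforms occur in the cohomology of Shimura curves of growing level. We take many copies of one such curve and join them by annuli inside a disc of ordinary reduction. Each annulus moves the Hodge filtration slightly and adds ordinary characters to the cohomology. Through extensions by these characters, a subquotient can move in directions that are forbidden to a direct summand. The main point is that this corrects any error below a threshold \emph{independent of the level}. The idea of killing obstructions by adding many small pieces is borrowed from Graber--Harris--Starr \cite{GHS} and Ramakrishna \cite{Ra}. That of first reaching high precision and then applying Hensel's lemma with a fixed loss comes from \cite{FKP}. Our description of cohomology by primitives with logarithmic terms is modelled on Coleman--Iovita \cite{CI}.

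In \S2 we collect standard facts. In \S3 we fix a tower of Shimura curves and enlarge $V$ by ordinary characters. In \S4 we compute the effect of one annulus, and in \S5 we determine what these effects generate. In \S6 we obtain approximate solutions from newforms. In \S7 we correct them, construct the curves, and prove Theorem~\ref{T:main}.

\section{Background}

\subsection{Notation}
We normalize $v(p)=1$ and $\log p=0$. The cyclotomic character is $\chi$. The weights of a de Rham representation are the jumps of its Hodge filtration, so $\chi^{-1}$ has weight $1$. A Weil number of weight $w\in\Z$ is an algebraic number, integral away from $p$, whose conjugates all have absolute value $p^{w/2}$.

\begin{lemma}\label{L:formal}
Tensor products of representations that come from geometry come from geometry. An irreducible $V$ comes from geometry if $V|_{G_K}$ shares a constituent with the cohomology of a smooth projective variety over a finite extension $K$. Unramified characters with Weil eigenvalue come from geometry.
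\end{lemma}
\begin{proof}
The first two assertions follow from the K\"unneth formula and Frobenius reciprocity. Let $\alpha$ be a Weil number that is a unit in $\Qb$. Place it in a CM field whose chosen $p$-adic place $\mathfrak p$ differs from $\bar{\mathfrak p}$. This field contains an integral Weil number $\pi$ divisible by every $p$-adic place except $\mathfrak p$. Then $\alpha\pi^n$ is integral for large $n$, so by Poincar\'e duality we may assume $\alpha$ integral. If it is not a root of unity, it is a power of an integral Weil number of weight one. By Honda \cite{Ho}, the latter gives an unramified constituent of $H^1$ of a CM abelian variety over some $K$.
\end{proof}

\subsection{Period sheaves}\label{S:period}
On smooth rigid curves we use the exact sequence of pro-\'etale sheaves
$0\to\Q_p\to\Be\to\BdR/\BdR^+\to0$; see \cite{Sc,LB}. Scholze attaches a $\BdR^+$-local system to a bundle with connection and Griffiths transversal filtration. Its extension to $\BdR$ does not depend on the filtration.

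Let $\mathbb L_1,\mathbb L_2$ be de Rham local systems. Let $\mathbb F$ be an extension of $\mathbb L_2\otimes\Be$ by $\mathbb L_1\otimes\Be$ such that $\mathbb F\otimes\BdR$ is attached to an extension $\cl E$ of connections. A transversal filtration of $\cl E$ inducing the given ones on sub and quotient defines a $\BdR^+$-lattice. By the snake lemma, its intersection with $\mathbb F$ is an extension of $\mathbb L_2$ by $\mathbb L_1$.

For a unit $z$, let $\mathbb K(z)$ be the Kummer extension of $\Q_p(-1)$ by $\Q_p$. If $|z-1|<1$, the horizontal splitting given by $\log z$ splits $\mathbb K(z)\otimes\Be$.

\begin{lemma}\label{L:disc}
Let $\Delta$ be a closed disc over $\mathbb C_p$. Then $H^0(\Delta,\Be)=B_e$, and every class in $H^1(\Delta,\Be)$ dies on discs of smaller radius.
\end{lemma}
\begin{proof}
By the Poincar\'e lemma, $H^0(\Delta,\BdR)=B_{dR}$, and $H^1(\Delta,\BdR/\BdR^+)$ dies on shrinking $\Delta$. So after shrinking, a class comes from $H^1(\Q_p)$. After shrinking again it is a multiple of the Kummer class of some $z$ with $|z-1|<1$, which dies in $\Be$.
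\end{proof}

\subsection{Shimura curves}\label{S:shimura}
Fix an indefinite quaternion division algebra over $\Q$ that is split at $p$. Let $\cl Y/\Z_p$ be the smooth proper model of a geometrically connected Shimura curve $Y$ of sufficiently small level prime to $p$. The relative $H^1$ of the universal abelian surface $\cl A$ is $\mathbb U^{\oplus2}$ with $\mathbb U$ of rank two. For $k\geq0$ put $\VV=\operatorname{Sym}^k\mathbb U$, with de Rham bundle $\cl V$, and put $\cl N=\cl V/\Fil^1$.

Let $y$ be the canonical lift of an ordinary point. Near $y$, the system $\mathbb U$ is the Kummer extension of the Serre--Tate parameter, up to unramified twists \cite{Ka}. Hence $\VV\otimes\Be\simeq\VV_y\otimes\Be$ there. We have $L:=D_{cris}(\VV_y)=\bigoplus_{i=0}^kL_i$, with $L_i$ of rank one and weight $i$. Identify $L$ with the polynomials in $T$ of degree at most $k$, so that $T^i$ spans $L_i$. There is a local coordinate $t$ at $y$ such that $\Fil^j\cl V$ consists of the multiples of $(T-t)^j$. Setting $T=t$ trivializes $\cl N$. The de Rham complex of $\cl V$ is quasi-isomorphic to
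\[
\partial:\cl N\longrightarrow\cl N^{-1}\otimes\Omega^1,\qquad \partial\nu=\nu^{(k+1)}dt .
\]
We call sections of $\cl N^{-1}\otimes\Omega^1$ \emph{forms}.

\section{Setup}

Until \S\ref{S:converse} we assume $p\geq5$. We fix an absolutely irreducible two-dimensional de Rham representation $V$ over a finite extension $E/\Q_p$. We assume that its weights are $0,k+1$, that $\chi^{k+1}\det V$ has finite order, and that $\WD(V)$ is special or irreducible.

\subsection{The tower}
Fix a level $p^c$ at $p$. Choose $K_1/\Q_p$ finite Galois such that $V$ and $Y(p^c)$ are semistable over $K_1$, and such that $y$, its endomorphisms and its preimages in $Y(p^c)$ are defined over $K_1$. Rescale $t$ so that it is a coordinate on a disc $|t|\leq p^2$ that splits in $Y(p^c)$. Put $\Delta=\{|t|\leq p\}$.

A \emph{level} is a curve $Y'=Y(p^c)\times_{\cl Y}\cl Y'$, where $\cl Y'\to\cl Y$ is a Galois congruence cover of level prime to $p$. Such covers are finite \'etale.

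\begin{defn}
We say that $V$ satisfies \textbf{(A)} if there are levels $Y_m$, subrepresentations $V_m\subset H^1(Y_{m,\Qb},\VV)\otimes E$, and isomorphisms $D_{st,K_1}(V_m)\simeq D_{st,K_1}(V)$ of unfiltered $(\varphi,N,\Gal(K_1/\Q_p))$-modules with coefficients in $E$, under which the Hodge lines of $V_m$ converge to that of $V$.
\end{defn}

\begin{theorem}\label{T:limit}
If $V$ satisfies \textbf{\upshape(A)}, then $V$ is a subquotient of $H^{k+1}$ of $\cl A^k\times_{\cl Y}C$ for some smooth projective curve $C$ finite over $Y$.
\end{theorem}

Let $K$ be a finite unramified extension of $K_1$ over which $\Delta$ splits in $Y'$. We write $\delta$ for the \emph{discs} of $Y'_K$ above $\Delta$. The \emph{exterior} $U$ is the complement of their interiors $|t|<p$. We will have to enlarge both $Y'$ and $K$, so we adopt the following conventions.
\begin{itemize}
\item ``Bounded'' and $O(\cdot)$ refer to constants independent of $Y'$ and $K$. Subscripts show further dependence.
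\item A $\Z_p$-submodule of a normed space is \emph{full} if it contains a ball about $0$ of radius $1/C$ with $C$ bounded.
\item ``Polynomially many'' means at most a polynomial in $[K:\Q_p]$.
\end{itemize}
The different of $K$ is bounded, and so is $\log$ on $K^\times$. Sections of $\cl N$ and forms carry the supremum norms given by the model $\cl Y$.

\begin{lemma}\label{L:coherent}
There is an integer $J$, independent of $Y'$ and $K$, with the following properties.
\begin{enumerate}
\item Analytic functions $h_\delta$ on the circles $|t|=p$ can be written $h_\delta=f+f_\delta+\sum_{n=1}^Jc_{\delta,n}t^{-n}$, with $f\in\cl N(U)$ and $f_\delta\in\cl O(\delta)$. The terms depend linearly and boundedly on $(h_\delta)$.
\item The norm of a holomorphic form on $Y'$ is bounded in terms of its first $J$ Taylor coefficients on the discs.
\item Suppose an $\cl N$-torsor on $Y'$ has sections over the tubes of an open cover of the special fibre of $\cl Y'$, and that they differ by at most $\epsilon$. Then it has a section on $U$ within $O(\epsilon)$ of them.
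\end{enumerate}
\end{lemma}
\begin{proof}
Extend the direct image of $\cl N$ from $Y(p^c)$ to a vector bundle $\cl F$ on $\cl Y$, and filter it by line bundles. An \'etale cover multiplies their degrees, the degree of $y$ and $2g-2$ by the same factor. Hence $H^1(\cl Y',\cl F(Jy))=0$ for one $J$ and all $\cl Y'$, which gives (3).

Let $\tau$ be an integral parameter at $y$. By the same vanishing, each integral polar part $\tau^{-n}$ with $n>J$ at a point above $y$ belongs to an integral meromorphic section, up to poles of order at most $J$ above $y$. The norm of that section on $U$ is bounded by that of $\tau^{-n}$ on the circle. Expanding $h_\delta$ in Laurent series gives (1). For (2), the same degree argument gives $H^0(\cl F'(-Jy))=0$ on the special fibre of $\cl Y'$, where $\cl F'$ extends the direct image of the sheaf of forms.
\end{proof}

\subsection{An extension of $V$}
We now attach to $V$ all the ordinary characters that the annuli can produce. Regard $V$ as a $\Q_p$-representation of $G_K$ and put $D(V)=D_{st,K}(V)$. Choose over $K_1$ a basis of $D(V)_K$ that splits the filtration. The module $\St=D_{st}(\mathbb K(p))$ has a natural basis of weights $0,1$. Put $M_0=L_0$, put $M_j=L_j\oplus(L_{j-1}\otimes\St)$ for $1\leq j\leq k$, and define
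\[
D=D(V)\oplus\bigoplus_{j=0}^kS_j\otimes_{\Q_p}M_j,\qquad
S_j=\Hom_{\Q_p}\bigl(\Hom_K(D_K^{>j},K),\Q_p\bigr).
\]
Here $D_K$ is graded by weight. The definition is by descending induction, since $D_K^{>j}$ involves only the $S_i$ with $i>j$. All these spaces inherit norms, and their dimensions are polynomial in $[K:\Q_p]$.

There is a tautological map $D_K^{>j}\to S_j\otimes K$, which we extend by zero on lower weights. Let $\mathsf n$ be the endomorphism of $D_K$ that has this map as its component in each weight $j$ copy of $S_j\otimes K$, and has no other components. Filter $D_K$ by $F^j=(1+\mathsf n)D_K^{\geq j}$. Put
\[
W=\Hom_K(F^1,K)\ \supset\ W_V=\Hom_K(\Fil^1D(V)_K,K).
\]

A linear form on $S_i$ defines a $(\varphi,N)$-map $D\to L_i$, which we write as $r_iT^i$ with $r_i\in\Hom_K(D_K,K)$. Let $R_i$ be the $\Q_p$-space of these $r_i$. A linear form on $S_{i+1}$ defines a $(\varphi,N)$-map $D\to L_i\otimes\St$. We write its components of weights $i+1$ and $i$ as $r_iT^i$ and $-\tilde r_iT^i$. Let $R_i'$ be the space of these $r_i$. Put $R=\bigoplus R_iT^i$ and $R'=\bigoplus R_i'T^i$. Setting $T=t$, we also view elements of $R$ and $R'$, and the $\tilde r$ for $r\in R'$, as $W$-valued polynomials.

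\begin{lemma}\label{L:P}
\begin{enumerate}
\item $D=D_{st}(P)$ for a representation $P$ of $G_K$ with quotient $V$.
\item The restrictions $R_i\to\Hom_K(F^{i+1},K)$ and $R'_i\to\Hom_K(F^{i+2},K)$ are isometric bijections.
\item For $j\geq1$, the norm of $d\in F^j$ is the largest absolute value taken on $d$ by the unit balls of $W_V$, of $R_i$ and $\tilde R_i'$ for $i\geq j$, and of $R_i'$ for $i\geq j-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $\mathsf n$ sends $S_j\otimes M_j$ into the summands with smaller index. So $D$ is an iterated extension of $D(V)$ and the $S_j\otimes M_j$. It is therefore weakly admissible, and (1) follows from \cite{CF}. Part (2) is the definition of the tautological map. Since $\mathsf n$ is integral and lowers weights, $F^j$ projects isometrically onto $D_K^{\geq j}$, which is (3).
\end{proof}

Let $g$ be a $W$-valued analytic function near $a\in\cl O_K$. Say that $g$ has \emph{order $\geq n$} at $a$ if $g(d)$ vanishes to order at least $j+n$ for all $j\geq1$ and $d\in F^j$. By Lemma~\ref{L:P}(2), solving from the top coefficient down, there are unique $\pi_ag\in R$ and $\pi'_ag\in R'$ such that $g-\pi_ag$ has order $\geq0$ and $g-\pi_a'g$ has order $\geq-1$. Define
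\[
\beta_ag=(\beta_a^jg)\in\bigoplus_{j\geq1}\Hom_K(F^j/F^{j+1},K),\qquad
\beta_a^jg(d)=\tfrac1{j!}(g-\pi_ag)^{(j)}(a)(d).
\]
The maps $\pi_a,\pi'_a,\beta_a$ are bounded and $\Q_p$-linear in the $(k+1)$-jet of $g$ at $a$. As maps on jets, they are polynomials of bounded degree in the $\Q_p$-coordinates of $a$.

\subsection{Classes}
A \emph{class} on $Y'_K$ consists of a de Rham extension of a representation $V'$ of $G_K$ by $\VV$, and an equivariant $B_e$-linear map $V\otimes B_e\to V'\otimes B_e$. Classes are added by Baer sum. By pullback, a class gives an extension $\mathbb F$ of $P\otimes\Be$ by $\VV\otimes\Be$, and an extension $\cl E$ of $D_K\otimes\cl O$ by $\cl V$. The lifts of $F^1$ to $\cl E/\Fil^1\cl V$ form a torsor $\cl T$ under $W\otimes\cl N$.

\begin{lemma}\label{L:split}
The extension of $V\otimes\Be$ given by a class splits uniquely over each disc. Thus sections of $\cl T$ over a disc are $W$-valued functions.
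\end{lemma}
\begin{proof}
The Weil--Deligne representations of $M=V^*\otimes\VV_y$ and $M^*(1)$ are pure of weight $-1$, so $D_{cris}^{\varphi=1}$ vanishes for both. Hence $(M\otimes B_e)^{G_K}=0$ and $H^1_e(K,M)=H^1_g(K,M)$ by \cite{BK}. The fibre at $t=0$ is a class in $H^1(K,M\otimes B_e)$ that dies over $B_{dR}$. It therefore comes from $H^1_g$, and so it splits uniquely. By Lemma~\ref{L:disc}, splittings over $\delta_{\mathbb C_p}$ exist and correspond bijectively to splittings of the geometric fibre.
\end{proof}

\section{Handles}

For $r\in R'$ and a unit $z$, we use a symbol $r\Log z$ that is linear in $r$ and takes products in $z$ to sums. If $z/z_0$ is a principal unit for some $z_0\in K^\times$, we impose
\begin{equation}\label{E:Log}
r\Log z=r\log z+v(z_0)\,\tilde r .
\end{equation}

Fix $a\in\cl O_K$ and a radius $\kappa\in p^{-\mathbb N}$, and put $u=t-a$. Let $A^+$ be the Banach space of $W$-valued analytic functions on $|u|\leq\kappa$. Let $A^-$ be the space of \emph{singular parts}
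$s=r\Log u+\sum_{n>0}w_nu^{-n}$, convergent for $|u|\geq\kappa$, with norm $\max(|r|,|w_n|\kappa^{-n})$. We call $r\in R'$ the \emph{residue} of $s$. For $b=(b_j)$ in the target of $\beta_a$, put
\[
\sigma_a(b)=r\Log u-b_1/u,
\]
where $r\in R'$ is determined by $r(d)\equiv-j(j-1)b_j(d)u^{j-2}\pmod{u^{j-1}}$ for $d\in F^j$ and $j\geq2$.

For small $q\in K^\times$, the annulus $zz'=q$, $|z|,|z'|\leq\kappa$ is a double cover of $|u|\leq\kappa$ through $u=z+z'$. Put $\omega=z-z'$ and $\ell=\frac12\Log(z/z')$. Let $\cl H_q$ be the space of $\phi=\omega h+r\ell$, with $h\in A^+$ and $r\in R'$, such that for $d\in F^j$ the $t$-derivatives of $\phi(d)$ of order less than $j$ have no pole at $\omega=0$. On the circle $|z|=\kappa$ we have
\[
\omega=u(1-4q/u^2)^{1/2},\qquad \ell=\Log u-\tfrac12\Log q+\log(z/u).
\]
In this way $\cl H_q\subset A^+\oplus A^-$.

\begin{lemma}\label{L:handle}
For $|q|$ small in terms of $\kappa$, there are $\Q_p$-linear maps $S_q:A^+\to A^-$ with $S_0=0$ and $f+2S_qf\in\cl H_q+R$ for $q\neq0$. On $|q|\leq\epsilon$, the operator $S_q-\sigma_a(q\beta_a(\cdot))$ is Lipschitz in $q$ with constant $O_\kappa(\epsilon)$.
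\end{lemma}
\begin{proof}
Since $du=\omega\,dz/z$, the module $\Q[u,q]\omega\oplus\Q[u,q]\ell$ is stable under an operator $I$ of integration in $u$. For $1\leq j\leq k+1$ put $c_{n,j}=n!/(n-j+1)!$ and
\begin{align*}
\Phi_j(u^n)&=c_{n,j}I^{j-1}(u^{n-j}\omega)&&(j\leq n\leq2j-2),\\
\Phi_j(u^n)&=u^{n-2j+1}\omega^{2j-1}&&(n\geq2j-1),\\
\Psi_j(u^n)&=c_{n,j}I^{j-1}(u^{n-j+1}\ell)&&(j-1\leq n\leq k-1).
\end{align*}
Their derivatives of order less than $j$ have no poles. The map $\Phi_j$ is bounded and is the identity modulo $q$. The coefficient of $\ell$ in $\Phi_j(u^n)$ is divisible by $q$ and has degree at most $j-2$. The coefficient of $\ell$ in $\Psi_j(u^n)$ is $u^n$ modulo $q$.

Take an orthonormal basis of $F^1$ adapted to the filtration. Apply $\Phi_j$ to the coordinates of weight $j$ of $f-\pi_af$. The projection $\pi'_a$ is bounded, so there is a unique combination of the $\Psi_j(u^n)$, of size $O_\kappa(q)$, whose addition brings the coefficient of $\ell$ into $R'$. Adding back $\pi_af$, we obtain
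\[
f+N_q^+f+N_q^-f\in\cl H_q+R,\qquad N_q^\pm f\in A^\pm .
\]
Here $N_q^-$ is a power series without constant term in the coordinates of $q$, bounded on a fixed ball. The operator $N^+_q$ is a combination of $1$, $\log q$ and $v(q)$ with such series as coefficients. Put $2S_q=N_q^-(1+N_q^+)^{-1}$.

Use $\omega=u-2q/u+O(q^2)$. To first order in $q$, the only $\Phi_j(u^n)$ with a singular part is $\Phi_j(u^j)$. That part is $-2q/u$ if $j=1$, and $-2j(j-1)qu^{j-2}\Log u$ if $j\geq2$. So the linear term of $N_q^-$ is $2\sigma_a(q\beta_a(\cdot))$. All other terms of $S_q$ vanish to second order. The Lipschitz bound follows, because $\log$ and $v$ are bounded and change by $O(|q-q'|/|q|)$ between $q$ and $q'$ when $|q'|\leq|q|$.
\end{proof}

\begin{defn}
A \emph{network} over $Y'_K$ consists of a finite set of \emph{sheets} $x$, which are copies of $Y'_K$, and a finite set of \emph{handles}. A handle is given by two distinct sheets $x,x'$, a disc $\delta$, data $a,\kappa,q$ as above, and a \emph{twist} $\zeta\in\mu_{p-1}(\Z_p)$. The discs $|t-a|\leq\kappa$ of the handles on a given $(x,\delta)$ must be disjoint. The \emph{strength} of the network is the largest norm of the operators $S_q$.

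A \emph{section} $\nu$ of the network assigns to each sheet a class, a section of its torsor $\cl T$ over $U$, and functions $\nu_{x,\delta}$. Each $\nu_{x,\delta}$ is the sum of an analytic function on $\delta$ and of singular parts at the handles on $(x,\delta)$. The largest norm of these summands is the \emph{size} of $\nu$.
\begin{itemize}
\item The \emph{error} at $(x,\delta)$ is the difference, on $|t|=p$, between $\nu_{x,\delta}$ and the section over $U$. It has the form $r\Log t+h$, and its norm is $\max(|r|,\|h\|)$.
\item At a handle, write $\nu_{x,\delta}=f+s$ and $\zeta\nu_{x',\delta}=f'+s'$ in $A^+\oplus A^-$. The \emph{mismatches} are $s-S_q(f-f')$ and $s'+S_q(f-f')$.
\end{itemize}
The \emph{defect} of $\nu$ is the largest norm of its errors and mismatches.
\end{defn}

Twists are $1$ unless stated otherwise. A singular part of norm $1$ has norm $O(1)$ on $|t|=p$ and on the discs of the other handles, whatever their radii.

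\begin{proposition}\label{P:glue}
Let $\nu$ be a section of defect zero. Assume that for each non-zero $d\in F^1$, some $\nu_{x,\delta}(d)$ has non-zero $(k+1)$-st derivative. Then the conclusion of Theorem~\ref{T:limit} holds.
\end{proposition}
\begin{proof}
Discard the handles with $q=0$. Replace each sheet by $p-1$ sheets carrying the multiples of $\nu$ by $\mu_{p-1}$, so that all twists become trivial. For each handle, remove $|t-a|<\kappa$ from its two sheets and glue in the annulus. This gives a smooth rigid curve $C$ finite over $Y_K$, which is therefore projective. It is covered by exteriors, punctured discs and annuli. These meet in circles, with no triple intersections.

On an annulus put $\nu=\frac12(f+f'+\phi)$, where $\phi\in\cl H_q$ is congruent to $(1+2S_q)(f-f')$ modulo $R$. As $\phi$ is odd under $z\leftrightarrow z'$, this agrees modulo $R$ with $f+s$ and $f'+s'$ on the two boundary circles.

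On a punctured disc or an annulus, write $\nu=h+\sum r_i\Log z_i$. Let $\mathbb F$ be the Baer sum of the pullbacks of $\VV\otimes\mathbb K(z_i)\otimes\Be$ along $r_i:P\otimes\Be\to\VV(-1)\otimes\Be$. Its connection is $\cl E=\cl V\oplus(D_K\otimes\cl O)$, with $\nabla d=\sum r_i(d)\,dz_i/z_i$. Lift $d\in F^j$ to
\[
d+\sum_{n<j}\nu^{(n)}(d)\frac{(T-t)^n}{n!}-\sum_ir_i(d)(T)\Log z_i\pmod{\Fil^j\cl V}.
\]
The logarithms cancel, and there are no poles by the definition of $\cl H_q$. The derivative of this lift lies in $\Fil^{j-1}\cl V\otimes\Omega^1$, so the lifts define a transversal filtration of $\cl E$. On an exterior we use the $\mathbb F$ of the class, and the same formula in local horizontal frames. By \S\ref{S:period} we obtain an extension of $P$ by $\VV$ on every piece.

These extensions are isomorphic on the circles. Indeed, adding an element of $R$ is an automorphism of $\mathbb F$. Relation \eqref{E:Log} records the splitting of $\mathbb F$ by $\log z$ when $z$ is a principal unit, and by the map $D\to L\otimes\St$ when $z=p$. So the extensions glue, and give a $G_K$-map $P\to H^1(C_{\overline K},\VV)$.

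Let $P'$ be its kernel. The extension of $P'$ splits over $C_{\mathbb C_p}$. On a small disc where $\nu$ is analytic, the splitting is a constant $b\in\Hom(P',\VV_y)\otimes B_e$ by Lemma~\ref{L:disc}. It respects the $\BdR^+$-lattices. So for $d\in\Fil^1D_{dR}(P')$ we have $\nu(d)\equiv b(d)(t)$ modulo $\Fil^1B_{dR}$, and $\nu(d)$ is a polynomial of degree at most $k$. Hence $d=0$, and $P'$ has only the weight $0$. A constituent of $V|_{G_K}$ with a non-zero weight thus occurs in $H^1(C_{\overline K},\VV)$. This group is a summand of $H^{k+1}(\cl A^k\times_{\cl Y}C)$, and Frobenius reciprocity concludes.
\end{proof}

\section{Multipoles}

The \emph{centres} are the points $t=0,p,2p,1,1+p$. For a centre $t_0$ put $\Delta(t_0)=\{|t-t_0|\leq p^{-2}\}$. Each centre $t_0$ admits non-zero centres $t_1,t_2$ with $v(t_0-t_1)=1$ and $v(t_0-t_2)=0$.

Fix a $\Z_p$-basis of $\cl O_K$. A \emph{multipole} of order $n$ at a centre $t_1$ is a sum $\Lambda=\sum_{|\alpha|\leq n}q_\alpha\partial^\alpha$. Here $q_\alpha\in K$, and the $\partial^\alpha$ are the partial derivatives at $a=t_1$ in the coordinates of $a$. Its norm is $\max|q_\alpha|$. We put
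\[
\Lambda[g]=\sum_\alpha\partial^\alpha\sigma_a(q_\alpha\beta_ag).
\]
This is the sum of a term $r\Log(t-t_1)$ and a Laurent polynomial in $t-t_1$. It depends only on the $(n+k+1)$-jet of $g$.

\begin{lemma}\label{L:sample}
Let $g$ be analytic on $|t-t_1|\leq\kappa_0$. Let $\rho$ be a power of $p$ with $|\rho|$ small, and $\gamma\in K$ a root of unity of order prime to $p$. At the points $a=t_1+\rho\gamma+\rho^2\alpha$, $|\alpha|\leq n$, there are weights $q_a=O_{n,\rho}(\|\Lambda\|)$, linear in $\Lambda$ and independent of $g$, such that
\[
\sum_a\sigma_a(q_a\beta_ag)=\Lambda[g]+O_{n,\kappa_0}(|\rho|\,\|\Lambda\|\,\|g\|)\qquad\text{on }\kappa_0\leq|t-t_1|\leq p.
\]
\end{lemma}
\begin{proof}
The map $a\mapsto\sigma_a(q\beta_ag)$, with values in singular parts on this region, is a power series in the coordinates of $a$ that is bounded on a fixed ball. Replace its derivatives at $t_1$ by finite differences of step $\rho^2$ at $t_1+\rho\gamma$.
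\end{proof}

Here a multi-index $\alpha$ is read as an element of $\cl O_K$. We call this \emph{sampling} $\Lambda$ at \emph{scale} $\rho$ and \emph{colour} $\gamma$. Handles at these points will have radius $|\rho|^3$. Their discs are disjoint from each other, and from those of any other colour at any scale. The number of colours grows exponentially with $[K:\Q_p]$.

\subsection{Producing errors}
Let $\cl G$ be an orthonormal $\Q_p$-basis of $W[t]_{\leq k+1}$ made of monomials.

\begin{lemma}\label{L:errors}
Each $e=r\Log t+\sum_{n=1}^Jw_nt^{-n}$ equals $\sum_{g\in\cl G}\Lambda_g[g]$ up to a polynomial. The $\Lambda_g$ are multipoles at $0$ of bounded order, depending linearly and boundedly on $e$. Moreover, the residues of the $\sigma_a(b)$ with $a\in\Z$ and $|b|\leq1$ span a full submodule of $R'$.
\end{lemma}
\begin{proof}
We only use $a\in\Z_p$. Let $b(a)$ be a polynomial. Extend $b_j(a)$ to $w_j(a)\in W$. Then $b(a)=\beta_a\sum w_j(a)(t-a)^j$, so $b(a)$ is a $\Q_p[a]$-combination of the $\beta_ag$ with $g\in\cl G$. Hence all Taylor coefficients of $\sigma_a(b(a))$ at $a=0$ have the form $\sum\Lambda_g[g]$.

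For a polynomial $f$ put $r_a=\pi_a'f$. Then $\partial_ar_a$ has order $\geq-2$ at $a$, and $f(a)-r_a(a)$ vanishes on $F^2$. Therefore
\[
\partial_a\bigl(r_a\Log(t-a)\bigr)+\frac{f(a)}{t-a}
\]
is of the form $\sigma_a(b(a))$, up to a polynomial in $t$.

Take $f=wt^m$ with $m\geq k$. Then $r_a=\sum_ic_i(m)a^{m-i}t^i$, where the $c_i$ are polynomials in $m$ of degree less than $k$. For $n\geq1$, the coefficient of $a^{m+n-1}$ in the display is
\[
\Bigl(w-(m+n)\sum_i\frac{c_i(m)}{n+i}\Bigr)t^{-n}.
\]
This is a polynomial in $m$ with value $wt^{-n}$ at $m=-n$. So interpolation in $m$ produces $wt^{-n}$.

Given $r\in R'$, take $f\equiv0\pmod{t^k}$ and $f\equiv r\pmod{(t-1)^k}$. Then $r=\int_0^1\partial_ar_a\,da$. The integrand is a polynomial of bounded degree. So $r$ is a bounded combination of its Taylor coefficients at $0$, and also of its values at integers.
\end{proof}

\subsection{Producing jets}
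The next lemma is where the monodromy of $\VV$ is used.

\begin{lemma}\label{L:indep}
Let $\xi_1^{(k+1)}dt,\dots,\xi_m^{(k+1)}dt$ be the expansions at $t_1$ of linearly independent meromorphic forms on $Y_{K_1}$, regular at $t_1$. Then $1$ and the derivatives $\xi_\mu^{(l)}$, $l\geq0$, are linearly independent over $K_1[t]$.
\end{lemma}
\begin{proof}
Embed $K_1$ in $\mathbb C$. Then $t$ becomes a M\"obius transform of the uniformizing variable. The $\xi_\mu^{(k+1)}$ become meromorphic automorphic forms of weight $k+2$ for a Zariski dense $\Gamma\subset\mathrm{SL}_2(\mathbb C)$.

A relation says that $\sum_{s,l}t^s\xi_{s,l}^{(l)}$ is a polynomial, for some linear combinations $\xi_{s,l}$ of the $\xi_\mu$. Differentiating many times gives a linear differential equation, with polynomial coefficients, for the vector $(\xi_{s,l}^{(k+1)})$. By analytic continuation it holds for all translates of this germ under $\Gamma$. This is a Zariski closed condition on the translating matrix, so it also holds for the affine maps $t\mapsto\lambda t+b$. Hence
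\[
\sum_{s,l}\lambda^{l-s}(t-b)^s\xi_{s,l}^{(l)}(t)
\]
is a polynomial for all $\lambda\neq0$ and $b$. Separating powers of $b$ from the top down, and then powers of $\lambda$, shows that every $\xi_{s,l}$ is a polynomial. A polynomial automorphic form of positive weight for $\Gamma$ is $\mathrm{SL}_2$-invariant, and so it is zero. Thus $\xi_{s,l}=0$.
\end{proof}

For a polynomial $g$ and $q\in\cl O_K$, let $r(a)$ be the residue of $\sigma_a(q\beta_ag)$. Write $r(a)=\sum_{i=0}^{k-1}r_i(a)(t-a)^i$, and let $r_{-1}(a)$ be the coefficient of $1/(t-a)$. Let $M(g,q)\subset W$ be the $\cl O_K$-span of all $r_i(a)$ with $a\in\cl O_K$.

\begin{lemma}\label{L:jets}
Let $g$ have bounded degree and norm, let $t_0,t_1,t_2$ be centres as above, and fix $n$. Let $g'$ be an element of $M(g,q)[t]_{\leq k+1}$, or let $g'=\widetilde{r(a_0)}$ for some $a_0\in\cl O_K$. Then there are multipoles $\Lambda_1,\Lambda_2$ at $t_1,t_2$ and an analytic function $h$ on $\Delta$ such that
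\[
\psi=h+\Lambda_1[g]+\Lambda_2[g]
\]
has total residue zero, extends to a section of $W\otimes\cl N$ on the exterior of $\Delta$ in $Y_K$, and satisfies $\psi\equiv g'\pmod{(t-t_0)^n}$. All orders and norms are $O_n(1)$.
\end{lemma}
\begin{proof}
Put $M=M(g,q)$, and let $e$ bound the degrees of the polynomials $r_i(a)$. In the first case start with $\Lambda_1=\Lambda_2=0$. In the second, let $\Lambda_1$ and $-\Lambda_2$ be $q$ times the evaluation at $a_0$ of the Taylor polynomial of degree $e$. The residues are then $r(a_0)$ and $-r(a_0)$. By \eqref{E:Log}, near $t_0$ the sum $\Lambda_1[g]+\Lambda_2[g]$ is $g'$ plus a function whose jet has coefficients in a bounded multiple of $M$.

In both cases the obstruction to finding $h$ is a bounded element of $H^1(Y_{K_1},\cl N(-nt_0))\otimes M$. If it vanishes, $h$ can be chosen bounded. Let $\xi_\mu^{(k+1)}dt$ be a basis of the dual space, which consists of the forms with a pole of order at most $n$ at $t_0$. Take $\xi_\mu$ vanishing to order $k+1$ at $t_1$.

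Let $\Lambda$ be a $\Q_p$-linear combination of derivatives at $t_1$ that kills polynomials of degree at most $e$. Then $(q\Lambda)[g]$ is a Laurent polynomial. Adding $q\Lambda$ to $\Lambda_1$ changes the $\mu$-th coordinate of the obstruction by
\[
\Res_{t_1}\bigl((q\Lambda)[g]\,\xi_\mu^{(k+1)}dt\bigr)=\Lambda\Bigl(\sum_{i=-1}^{k-1}c_i\,r_i(a)\,\xi_\mu^{(k-i)}(a)\Bigr),
\]
where $c_{-1}=1$ and $c_i=(-1)^{i+1}i!$. This formula follows by expanding the logarithms.

Fix $\mu_0$, $i_0$ and $a_1,b\in\cl O_K$. By Lemma~\ref{L:indep} there is a $K$-linear form $\lambda$ on $K[[a-t_1]]$, of bounded order and norm, with the following values for every polynomial $f$ of degree at most $e$. It kills $f$, it kills $f\xi_\mu^{(k-i)}$ for $(\mu,i)\neq(\mu_0,i_0)$, and it sends $f\xi_{\mu_0}^{(k-i_0)}$ to $bf(a_1)$.

Now write $\Q_p$-analytic functions of $a$ in terms of the conjugates $a_\tau$, $\tau\in\Gal(K/\Q_p)$. Let $\Lambda_\tau$ apply $\lambda^\tau$ in the variable $a_\tau$, and in the other variables evaluate at $a_1$ the Taylor polynomial of degree $e$. The sum $\Lambda=\sum_\tau\Lambda_\tau$ is Galois invariant, hence defined over $\Q_p$. It is bounded because the different of $K$ is bounded. For $\tau'\neq\tau$, the $\tau'$-component of $r_i\xi_\mu^{(k-i)}$ is a polynomial in $a_\tau$, so $\Lambda_\tau$ kills it. Thus $\Lambda$ changes only the $\mu_0$-th coordinate, by $c_{i_0}b\,r_{i_0}(a_1)$. Bounded combinations of these $\Lambda$ remove the obstruction.
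\end{proof}

For a set $G$ of polynomials, let $M(G)$ be the sum of the $M(g,q)$ with $g\in G$ and $q\in\cl O_K$. Let $R'(G)$ be the $\Z_p$-span of the corresponding residues $r(a)$. Starting from a set $G_0$, define
\[
G_{i+1}=G_i\cup M(G_i)[t]_{\leq k+1}\cup\widetilde{R'(G_i)} .
\]

\begin{lemma}\label{L:generate}
Let $G_0$ consist of bounded monomials $wt^n$, with $k<n\leq k+J$, whose coefficients span a full $\cl O_K$-submodule of $W_V$. Then $M(G_{2k})$ is full in $W$.
\end{lemma}
\begin{proof}
Put $\|d\|_i=\sup\{|w(d)|:w\in M(G_i)\}$. By the definition of $\sigma_a$,
\begin{equation}\label{E:beta}
\beta_a^jg(d)=O(\|d\|_i)\qquad(g\in G_i,\ d\in F^j,\ a\in\cl O_K).
\end{equation}
For $j=k+1$ and $a=1$ this gives $|d|=O(\|d\|_0)$ on $F^{k+1}$. Let $j\geq1$, and suppose $|d|=O(\|d\|_i)$ on $F^{j+1}$. Equivalently, $M(G_i)$ has full image in $\Hom_K(F^{j+1},K)$. It suffices to show that $d\in F^j$ is bounded when $\|d\|_{i+2}\leq1$. We use Lemma~\ref{L:P}(3).

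For $g\in M(G_i)[t]_{\leq k+1}$, the polynomial $g(d)$ is bounded. So $(\pi_1g)^{(j)}(1)(d)$ is bounded by \eqref{E:beta}. The coefficients of $\pi_1g$ of degree $\geq j$ depend only on $g|_{F^{j+1}}$. Choosing $g$ to agree on $F^{j+1}$ with $r_lt^l$, we find that the unit ball of $R_l$ is bounded on $d$ for each $l\geq j$. Now \eqref{E:beta} shows that $g^{(j)}(a)(d)$ is bounded for all $g\in G_{i+2}$ and all $a$. Taking $g\in G_0$ handles $W_V$.

The coefficients of degree $\geq j-1$ of the residue of $\sigma_a(b)$ depend only on the $b_l$ with $l>j$. Up to a bounded factor, these $b_l$ can be prescribed with $b=\beta_ag$ and $g\in M(G_i)[t]_{\leq k+1}$. By Lemma~\ref{L:errors}, $R'(G_{i+1})$ therefore has full image in $\bigoplus_{l\geq j-1}R'_l$. Each $r\in R'(G_{i+1})$ has coefficients in $M(G_{i+1})$, which handles $R'_l$ for $l\geq j-1$. Finally $\tilde r\in G_{i+2}$, so $\tilde r^{(j)}(a)(d)$ is bounded for all $a$. This handles $\tilde R_l'$ for $l\geq j$.
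\end{proof}

\section{Approximate sections}

Fix an affine cover of the special fibre of $\cl Y$. We norm $H^1_{dR}(Y'_{K_1},\cl V)$ by the least norm of a representing \v Cech cocycle for the complex $\partial$, on the preimages of the tubes of this cover.

\begin{lemma}\label{L:HK}
The operator $N$, and each fixed element of the Weil group, act on $H^1_{dR}(Y'_{K_1},\cl V)$ with bounded norm.
\end{lemma}
\begin{proof}
Let $\cl X$ be the pullback of $\cl A^k$ to a Galois-equivariant semistable model of $Y(p^c)$ over $\cl O_{K_1}$ that maps to $\cl Y$. Then $\cl X'=\cl X\times_{\cl Y}\cl Y'$ is finite \'etale over $\cl X$. By \cite{Ts}, the Weil--Deligne action is transported from the log-crystalline cohomology of $\cl X'$ by the Hyodo--Kato isomorphism.

The operators, the isomorphism and its inverse are constructed \'etale locally \cite[\S\S3--5]{HK}. After multiplication by a fixed power of $p$, they come from maps between projective systems of complexes of \'etale sheaves on the special fibre of $\cl X$. These maps restrict to the corresponding maps for $\cl X'$. So the operators are bounded for the lattice given by the logarithmic de Rham cohomology of $\cl X'$. The projector onto $\cl V$ and the quasi-isomorphism with the complex $\partial$ are also pulled back from $\cl Y$. They have fixed denominators, so this lattice induces our norm up to a bounded factor.
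\end{proof}

\begin{proposition}\label{P:start}
Assume \textbf{\upshape(A)} and let $\epsilon>0$. There are a level $Y'$, a field $K$ and a set $G_0$ as in Lemma~\ref{L:generate}, with bounds independent of $\epsilon$, with the following property. For each $g\in G_0$ and each disc $\delta$, the network with one sheet $x$ has a section of defect at most $\epsilon$ such that $|\nu_{x,\delta}-g|\leq\epsilon$ on $|t|\leq1$.
\end{proposition}
\begin{proof}
Let $d_m\to d$ be generators of the Hodge lines of $V_m$ and $V$, defined over $\Q_p$. Finitely many translates of $d$ under the Weil group and $N$ span $D(V)_{K_1}$ over $K_1\otimes E$. If $\WD(V)$ is irreducible this is clear. If it is special, it holds because $Nd\neq0$ by weak admissibility. Hence $d-d_m=A_md_m$, where $A_m\to0$ in the span of these finitely many operators.

Scale the embedding of $V_m$ so that the holomorphic form $f_m$ corresponding to $d_m$ has norm between $1/p$ and $1$. By Lemma~\ref{L:HK}, the de Rham class corresponding to $d$ is $f_m+o(1)$.

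Let $\lambda$ run over a basis of $\Hom_{\Q_p}(E,\Q_p)$. Each resulting map $V_m\to H^1(Y_{m,\Qb},\VV)$ is induced by an extension of $V_m$ by $\VV$ whose stalks come from relative cohomology of algebraic varieties. It is de Rham by \cite{LZ}. Condition \textbf{(A)} gives $V\otimes B_e\simeq V_m\otimes B_e$, and so we obtain a class. Through $\lambda$, view $f_m$ as a $W_V$-valued form. The estimate above says that $\cl T$ has local sections $\nu$ whose differences are $o(1)$ and which satisfy $\partial\nu=f_m+o(1)$. On the discs these sections are $W_V$-valued functions.

The form $f_m$ is defined over $\Q_p$, so it has the same norm at all embeddings of $E$. By Lemma~\ref{L:coherent}(2), as $\lambda$ and the disc vary, the terms $wt^n$ of $\nu$ with $k<n\leq k+J$ form a set $G_0$ as required.

It remains to isolate one term. Choose an endomorphism of the fibre at $y$, commuting with the quaternions, that is congruent to $1$ modulo $p^{c+1}$ and has no rational power. It defines a prime-to-$p$ Hecke operator fixing a point of the tower at the origin of the given disc. By Serre--Tate theory and the uniqueness in Lemma~\ref{L:split}, a scalar multiple $H$ of this operator acts by $\nu(t)\mapsto\nu(bt)$, where $b\in1+p\Z_p$ has infinite order. Put
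\[
Q(X)=\prod_{0\leq i\leq n',\ i\neq n}\frac{X-b^i}{b^n-b^i}.
\]
For $i>n'$, the value $Q(b^i)$ is a unit times a product of two Gaussian binomial coefficients, so it is integral. Since $\partial\nu$ is bounded on $\Delta$, for large $n'$ the function $Q(H)\nu$ is within $\epsilon$ of $wt^n$ on $|t|\leq1$.

Fix such an $n'$. The local sections $Q(H)\nu$ live on a deeper level and still differ by $o(1)$ as $m\to\infty$. For large $m$, Lemma~\ref{L:coherent}(3) gives a section of defect at most $\epsilon$. Finally, $\Gal(Y'/Y)$ permutes the discs transitively.
\end{proof}

\section{Construction of curves}

We assume \textbf{(A)} and construct a section as in Proposition~\ref{P:glue}. There are three steps: we produce sections with arbitrary jets, we use them to make the defect very small, and we remove the defect by a contraction.

\subsection{Sections with prescribed jets}

\begin{defn}
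A network \emph{realizes} a polynomial $g$ at a centre $t_0$, to order $n$ and within $\epsilon$, if the following holds. There is an analytic function $g^*\equiv g\pmod{(t-t_0)^n}$ on $\Delta(t_0)$. For each $(x,\delta)$ there is a section $\nu$ of defect at most $\epsilon$ such that $\nu_{x,\delta}$ is analytic on $\Delta(t_0)$ and within $\epsilon$ of $g^*$ there.
\end{defn}

\begin{proposition}\label{P:realize}
Given $i,n,\epsilon$, there is a level $Y'$ such that, for all large $K$, some network of strength at most $\epsilon$ realizes all of $G_i$ at all centres, to order $n$ and within $\epsilon$. Its handles lie at sampling points of non-zero centres and use polynomially many colours. The functions $g^*$ are $O_{i,n}(1)$, and the sizes of the sections are bounded independently of $K$.
\end{proposition}
\begin{proof}
The case $i=0$ is Proposition~\ref{P:start}. The realized polynomials form a $\Z_p$-module. So to pass from $G_i$ to $G_{i+1}$, it suffices to treat polynomially many pairs $(g',t_0)$ as in Lemma~\ref{L:jets}. Start from a network for $G_i$ with parameters $n',\epsilon'$. Take $n'\geq n$ so large that the multipoles of that lemma do not distinguish $g$ from $g^*$.

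Fix one pair, with its $g,\Lambda_1,\Lambda_2,\psi$. Sample both multipoles at scale $\rho$ with a new colour, and put
\[
\psi_\rho=h+\sum_a\sigma_a(q_a\beta_ag^*).
\]
Keep the exterior part of $\psi$, and pull everything back to $Y'$. Then $\psi_\rho$ has trivial class and errors $O(\rho)$, and it equals $\psi+O(\rho)$ on $\Delta(t_0)$.

Let $\cl I$ be the set of triples $\iota=(x,\delta,s)$ with $s\in\{1,2\}$. Let $\nu^\iota$ be a section realizing $g$ at $t_s$ on $(x,\delta)$. Take one copy of the network for each $\mathbf e\in\{\pm1\}^{\cl I}$, and put $\sgn\mathbf e=\prod e_\iota$. Let $\lambda\in\Z_p$ be small and non-zero. Whenever $\mathbf e$ and $\mathbf e'$ differ only at $\iota=(x,\delta,s)$, join $(x,\mathbf e)$ to $(x,\mathbf e')$ on $\delta$ by a handle at each sampling point $a$ of $t_s$. Give it the parameter $\lambda e_\iota\sgn(\mathbf e)q_a$, which is the same for $\mathbf e$ and $\mathbf e'$. An old section, repeated on every copy, has no mismatch at these handles. So everything realized before is still realized, with the same precision.

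Given $\mathbf e^0$, define a section by
\[
\nu_{(x,\mathbf e)}=\frac1{2\lambda}\sum_{\iota\in\cl I}(e_\iota-e_\iota^0)\,\nu^\iota_x+\sgn(\mathbf e)\,\psi_\rho .
\]
At a new handle we have $f-f'=e_\iota\nu^\iota_{x,\delta}/\lambda+O_\rho(1)$. By Lemma~\ref{L:handle},
\[
S_q(f-f')=\sgn(\mathbf e)\,\sigma_a(q_a\beta_ag^*)+O_\rho(\epsilon'+|\lambda|),
\]
and the main term is exactly the singular part of $\nu$. At an old handle, $\psi_\rho$ cancels in $f-f'$. So the defect is $O(\rho)+O_\rho(|\lambda|+\epsilon'/|\lambda|)$. On the copy $\mathbf e^0$ the section is $\pm\psi_\rho$.

Choose $\rho$, then $\lambda$, then $\epsilon'$ small enough. The new network realizes $g'$ at $t_0$, with $g'^*=\psi$. Repeat this for the other pairs with the same $\rho,\lambda,\epsilon'$.
\end{proof}

By Lemma~\ref{L:generate}, taking $i=2k+1$ realizes every $g\in\cl G$ at the centre $0$. We fix an order $n>k+1$ so large that the multipoles of Lemma~\ref{L:errors} do not distinguish $g$ from $g^*$.

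\subsection{Reducing the defect}

\begin{proposition}\label{P:reduce}
Let $\rho_1$ be a power of $p$ with $|\rho_1|$ small enough. For each $\epsilon>0$ there are a level $Y'$ and a constant $B$ such that, for each $\eta>0$ and all large $K$, there exist:
\begin{itemize}
\item a network of strength at most $\epsilon$, with no handle meeting $|t|<|\rho_1|$;
\item a section $\nu$ of size at most $B$ and defect at most $\eta$;
\item for each disc $\delta$ and each $g\in\cl G$, an involution $\theta=\theta_{\delta,g}$ of the sheets, without fixed points, such that
\begin{equation}\label{E:control}
|\nu_{x,\delta}-\nu_{\theta x,\delta}\mp g^*|\leq\epsilon\quad\text{on $\Delta(0)$, outside the discs of the handles.}
\end{equation}
\end{itemize}
The sign in \eqref{E:control} depends on $x$.
\end{proposition}
\begin{proof}
Take a network realizing $\cl G$ at $0$ within a small $\epsilon'$, by sections $\nu^\iota$ with $\iota=(x,\delta,g)$. Take one copy for each vector $(e_\iota)$ with entries in $\{0,1\}$, and put the section $\sum e_\iota\nu^\iota$ on it. Let $\theta_{\delta,g}$ send a sheet $x$ to the same sheet in the copy obtained by changing $e_{(x,\delta,g)}$. This gives \eqref{E:control}, with defect at most $\epsilon'$.

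We now show how to divide a defect $\eta'\leq\epsilon'$ by $p$. The section will change by $O_{\rho_1}(\eta')$, and the new handles will have strength $O_{\rho_1}(\eta')$ and use polynomially many new colours. Repeating this a number of times independent of $K$ proves the proposition. Throughout, the strength and the left side of \eqref{E:control} stay $O_{\rho_1}(\epsilon')$.

First subtract the mismatches from the singular parts. By Lemmas~\ref{L:coherent}(1) and \ref{L:errors}, after a further change of size $O(\eta')$ the errors are $-\sum_g\Lambda_{x,\delta,g}[g]$, with $\Lambda_{x,\delta,g}=O(\eta')$.

Next take $p^m$ identical copies of the network, indexed by $l=0,\dots,p^m-1$ modulo $p^m$. For each $(x,\delta,g)$ put $\Lambda=\pm\Lambda_{x,\delta,g}$, with the sign of \eqref{E:control}. For each $l$, join
\[
(x,l)\text{ to }(\theta x,l)\text{ by sampling }(l+1)\Lambda,\qquad
(x,l+1)\text{ to }(\theta x,l)\text{ by sampling }-(l+1)\Lambda,
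\]
on $\delta$ at scale $\rho_1$. Each disc of a sheet takes part in $4\,\#\cl G$ samplings. So polynomially many colours suffice to keep the handles disjoint. At each new handle add the singular parts $\pm\sigma_a(q\beta_a(f-f'))$ on its two sheets.

Up to the inaccuracy of the sampling and of \eqref{E:control}, these contributions cancel on $(\theta x,l)$. On $(x,l)$ they add up to $\Lambda_{x,\delta,g}[g]$ if $l\neq0$, and to $(1-p^m)\Lambda_{x,\delta,g}[g]$ if $l=0$. So the new errors are
\[
\eta'\bigl(O(\rho_1)+O(p^{-m})+O_{\rho_1}(\epsilon')\bigr).
\]
The mismatches are $O_{\rho_1}(\epsilon'\eta')$ at the old handles. They are $O_{\rho_1}(\eta'^2)$ at the new ones, by Lemma~\ref{L:handle}. Choose $\rho_1$ and $m$ first, and then $\epsilon'$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:limit}}

Take two copies of the network of Proposition~\ref{P:reduce}, and let $x\mapsto x^*$ exchange them. Consider all $(x,\delta,g)$, all $x'\in\{x^*,\theta_{\delta,g}x^*\}$ and all $\zeta\in\mu_{p-1}$. Join $x$ to $x'$ on $\delta$ by handles of twist $\zeta$, at the sampling points of the centre $0$, at a scale $\rho_2$ with $|\rho_2|$ much smaller than $|\rho_1|$. Again polynomially many colours suffice. The parameters $\mathbf q$ of these handles are our unknowns, and initially they are zero.

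Let $\Lambda$ be a multipole. Give the handles of twist $\zeta$ from $x$ to $x'$ the weights of $-\zeta^{-1}\Lambda/(p-1)$. To first order, and up to the sampling error, the singular parts on $x$ and on $x'$ add up to
\[
-\frac1{p-1}\sum_\zeta\zeta^{-1}\Lambda[\nu_x-\zeta\nu_{x'}]=\Lambda[\nu_{x'}],\qquad
\frac1{p-1}\sum_\zeta\zeta^{-2}\Lambda[\nu_x-\zeta\nu_{x'}]=0 .
\]
The second equality uses $p\geq5$. Apply this with opposite signs to the two choices of $x'$. By \eqref{E:control}, it produces $\Lambda[g]+O_{\rho_1}(\epsilon\|\Lambda\|)$ on $x$ alone.

Let $\cl D$ be the Banach space of all possible tuples of mismatches and errors, and let $\operatorname{Def}(\nu,\mathbf q)\in\cl D$ be the tuple attached to a section. For $\mathbf y\in\cl D$ we define $\nu_{\mathbf y}$ and $\mathbf q_{\mathbf y}$, linearly in $\mathbf y$, as follows. Start with the section of trivial class whose singular parts are the mismatches in $\mathbf y$. Then adjust its errors to those in $\mathbf y$, using Lemma~\ref{L:coherent}(1), Lemma~\ref{L:errors} and the previous paragraph. This determines $\mathbf q_{\mathbf y}$, and we include the first-order singular parts of the new handles in $\nu_{\mathbf y}$. Then
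\[
\operatorname{Def}(\nu+\nu_{\mathbf y},\mathbf q_{\mathbf y})=\operatorname{Def}(\nu,0)+\mathbf y+Q(\mathbf y),\qquad Q(0)=0.
\]
On $\|\mathbf y\|\leq\eta$, the map $Q$ has Lipschitz constant
\[
O_{\rho_1}(\epsilon)+O_{\rho_1}(B|\rho_2|)+O_{\rho_2,B}(\eta).
\]
The first term comes from \eqref{E:control} and from the old handles. The second is the sampling error of Lemma~\ref{L:sample}, applied with $\kappa_0=|\rho_1|/p$. The third comes from the new handles, by Lemma~\ref{L:handle}.

Choose in turn $\epsilon$, which fixes $Y'$ and $B$, then $\rho_2$, then $\eta$, and finally $K$. Then $\mathbf y\mapsto-\operatorname{Def}(\nu,0)-Q(\mathbf y)$ is a contraction of the ball $\|\mathbf y\|\leq\eta$. Its fixed point gives a section of defect zero.

Near $t=p\rho_1$, this section differs from $\nu$ by $O_{\rho_1}(\eta)$. Let $g=wt^{k+1}\in\cl G$. By \eqref{E:control}, the difference of its values on $x$ and $\theta x$ has $(k+1)$-st derivative
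\[
(k+1)!\,w+O(\rho_1)+O_{\rho_1}(\epsilon+\eta)
\]
at that point. The $w$ form an orthonormal basis of $W$, so these derivatives span $W$. Proposition~\ref{P:glue} now applies.\qed

\subsection{Proof of Theorem~\ref{T:main}}\label{S:converse}

The condition is necessary by \cite{dJ,Ts,Mo,KM}. For the converse we use the following case of \cite[Theorem A]{FKP}, where we take $p_0\geq5$.

\begin{theorem}[Fakhruddin--Khare--Patrikis]\label{T:FKP}
Let $p\geq p_0$. Let $\bar\varrho:G_\Q\to\mathrm{GL}_2(\cl O_E/\varpi)$ be odd and absolutely irreducible on $G_{\Q(\zeta_p)}$, and let $\mu$ be a geometric lift of its determinant. Let $S\ni p$ be a finite set of primes outside which both are unramified. For $\ell\in S$, let $\varrho_\ell$ be a local lift with determinant $\mu$, and suppose $\varrho_p$ is de Rham with distinct weights. Fix a component through each $\varrho_\ell$ of the generic fibre of the local lifting ring, with fixed inertial and Hodge type at $p$.

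Then there is a finite extension of $E$ over which, for every $m$, the representation $\bar\varrho$ has a geometric lift of determinant $\mu$ with the following property. At each $\ell\in S$ it lies on the chosen component and is congruent modulo $\varpi^m$ to a conjugate of $\varrho_\ell$.
\end{theorem}

Here ``geometric'' means finitely ramified and de Rham at $p$.

Let $V$ have Weil eigenvalues. By Lemma~\ref{L:formal} we may twist so that its weights are $0$ and $n\geq0$, and $\chi^n\det V$ has finite order. If $n=0$, then $V$ has finite image. If $n=1$ and $\WD(V)$ is special, then $V$ is a finite order twist of an extension of $E(-1)$ by $E$. Its class is a linear combination of the Kummer classes of $p$ and $p+p^2$, so it is a subquotient of $H^1$ of a union of two Tate curves. In all other cases $V$ is absolutely irreducible by weak admissibility. Put $k=n-1$. By Theorem~\ref{T:limit}, it remains to verify \textbf{(A)}.

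Enlarge $E$ so that $V$ has a lattice with semisimple reduction. That reduction is induced from $\Q_p\times\Q_p$ or from the unramified quadratic extension. Choose an imaginary quadratic field with this completion. Choose a character of it, of order prime to $p$, with the required components at $p$, and ramified at exactly one place above an auxiliary split prime. The reduction $\bar\varrho$ of its induction satisfies the hypotheses of Theorem~\ref{T:FKP}. By the Grunwald--Wang theorem, $\det\bar\varrho$ has a lift $\mu$ that equals $\det V$ at $p$ and such that $\chi^n\mu$ has finite order.

Take $\varrho_p=V$. Choose two primes at which $\bar\varrho$ and $\bar\chi$ are trivial, and take special lifts there. At the other ramified primes, twist the Teichm\"uller lift by a square root to get determinant $\mu$. We obtain global lifts whose restrictions $V_m$ at $p$ converge to $V$, and which are special at the two chosen primes for large $m$.

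These lifts are odd, geometric with distinct weights, and residually irreducible on $G_{\Q(\zeta_p)}$. So they are modular of weight $k+2$ by the theorem of Kisin and Tung \cite{Ki2,Tu}. Their level at $p$ is bounded, because their inertial type is fixed \cite{Sa}. By the Jacquet--Langlands correspondence and \cite{Ca}, each $V_m$ occurs in $H^1(Y_{m,\Qb},\VV)\otimes E$ for the quaternion algebra ramified at the two chosen primes.

By \cite[\S2]{Ki1}, the filtered $(\varphi,N,\Gal(K_1/\Q_p))$-modules form a locally free family over the potentially semistable lifting space. So in suitable bases those of $V_m$ converge to that of $V$. A special or irreducible Weil--Deligne representation has open conjugacy class among those with the same inertial type and determinant. Hence, for large $m$, the unfiltered modules are isomorphic by maps tending to the identity. This is \textbf{(A)}.\qed

\end{document}
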